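\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Slope, gonality and covering degree]{Sharp bounds for the slope of semistable fibrations in terms of gonality and covering degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f\colon X\to B$ be a semistable fibration of large genus. We prove that, if the general fiber has no morphism of degree $2,\dots,d-1$ onto a curve, then the slope of $f$ is at least $12(d-1)/(2d-1)-o(1)$. The constant is optimal for every $d$. We also find, for every $k$, the sharp lower bound for the slope when the general fiber has gonality $k$. It is governed by the least prime factor of $k$. No assumption of genericity, and none on ramification or monodromy, is made.
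\end{abstract}

\maketitle

\section*{Introduction and preliminaries}

We work over $\mathbb C$. Throughout, $f\colon X\to B$ is a \emph{semistable fibration} of genus $g\ge2$ which is not locally trivial. Thus $X$ is a smooth projective surface, $B$ is a smooth curve, and the fibers are connected reduced nodal curves without $(-1)$-curves. We write $F$ for the general fiber. Constructions made on $F$ are understood to be made on the geometric generic fiber, so they spread out after a finite base change.

\subsubsection*{Relative invariants}
Put $\kappa=\omega_f^2$ and $\lambda=\deg f_*\omega_f$, and let $\delta$ be the number of nodes in the fibers. Then $12\lambda=\kappa+\delta$, and the \emph{slope} is $\mathrm s(f)=\kappa/\lambda$. It is convenient to work with the opposite of the signature of $X$:
$$
\nu=8\lambda-\kappa=\frac{2\delta-\kappa}{3},\qquad \mathrm s(f)=\frac{8}{1+\nu/\kappa}.
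$$
These invariants make sense for any generically smooth family of nodal curves, if a node $xy=t^e$ is counted with its \emph{thickness} $e$. A base change multiplies them by its degree. We set
$$
\beta_d=\frac{d+1}{3(d-1)},\qquad\text{so that}\qquad \frac{8}{1+\beta_d}=\frac{12(d-1)}{2d-1}.
$$

\subsubsection*{Slope and gonality}
The slope inequality of Xiao \cite{X} and Cornalba--Harris \cite{CH} says that $\mathrm s(f)\ge4(g-1)/g$. In particular $\nu\le3\kappa$. The extremal fibrations are hyperelliptic, and it has long been asked which bound should replace this one when $F$ has higher gonality (see the introductions of \cite{CS}, \cite{BS} and \cite{E}).

Stankova-Frenkel \cite{SF} found the sharp bound $24(g-1)/(5g+1)$ for semistable trigonal fibrations. At the other end, $\mathrm s(f)\ge6(g-1)/(g+1)$ in odd genus and maximal gonality \cite{HM,K}. In between, Beorchia and Zucconi \cite{BZ} treat gonality four under additional hypotheses, and Lu and Zuo \cite{LZ} give a bound increasing with the gonality, which yields $\mathrm s(f)\ge4$ for non-hyperelliptic fibrations with $g\ge16$. For double covers of curves of genus $\gamma$, with $g>4\gamma+1$, Cornalba and Stoppino \cite{CS} proved the sharp bound $4(g-1)/(g-\gamma)$. Enokizono \cite{E} extended it to a class of cyclic covers of degree $n$, for which the bound is
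$$
\mathrm s_{n,\gamma}(g)=\frac{24(n-1)(g-1)}{2(2n-1)(g-1)-n(n+1)(\gamma-1)}.
$$

We show that, in large genus, these special covers already have the least possible slope. If $F$ has no morphism of degree $2,\dots,d-1$ onto a curve, then
$$
\mathrm s(f)\ge\frac{12(d-1)}{2d-1}-o(1)\qquad(g\to\infty)
$$
(Theorem \ref{main}). So an asymptotic slope below $24/5$, $36/7$, $16/3,\dots$ forces $F$ to be a cover of degree at most $2,3,4,\dots$, and these thresholds tend to $6$. If $F$ has gonality $k$, and $p$ is the least prime factor of $k$, then for large $g$
$$
\mathrm s(f)\ge \mathrm s_{p,\gamma_k}(g),\qquad \gamma_k=\max(0,\,2k/p-3)
$$
(Theorem \ref{gon}). Both results are sharp. Unlike those of \cite{CS} and \cite{E}, they are proved only for semistable fibrations, and we give no explicit lower bound for the genus.

\subsubsection*{Covers}
Let $F\to\Gamma$ have degree $N$, with $\Gamma$ of genus $\gamma$, and let $\widehat F$ be its Galois closure, with group $G$. The \emph{sheets} are the $N$ morphisms $p_i\colon\widehat F\to F$ over $\Gamma$. They form a transitive $G$-set $\Omega$, and a block of imprimitivity of size $n$ corresponds to an intermediate morphism $F\to\Gamma'$ of degree $n$. We count $\Omega$ as a block. For $i\ne j$ put
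$$
w_{ij}=\frac{\deg(p_i,p_j)^*\Delta}{\deg p_i^*\omega_F},
$$
where $\Delta\subset F\times F$ is the diagonal. The Hurwitz formula reads
$$
\sum_{j\ne i}w_{ij}=1-\theta,\qquad\theta=\frac{N(\gamma-1)}{g-1}.
$$
The cover is \emph{$\eta$-connected} if the pairs with $w_{ij}\ge\eta$ form a connected graph on $\Omega$.

As in \cite{CS}, the basic tool is the index theorem. We apply it on the Galois closure, where each ordering of the sheets gives a different inequality. The main difficulty is to find a good ordering when $G$ is arbitrary.

In section \ref{corr} we show that a low slope produces a cover of bounded degree. Section \ref{ord} constructs the ordering, and section \ref{red} relates orderings to the invariants of $f$. The bounds are proved in section \ref{bound}, and their sharpness in section \ref{ex}.

\section{Correspondences and covers}\label{corr}

For rational $t>0$ consider on $F\times F$ the divisor $L_t=t(K_1+K_2)-\Delta$, where $K_1,K_2$ are the pullbacks of the canonical class. Divisors of this kind were used to bound heights by Vojta \cite{Vo}.

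\begin{lemma}\label{jets}
If $L_t$ is ample, then $\delta\le(1+6t+12t^2)\kappa$.
\end{lemma}

\begin{proof}
Take $m$ large with $a=tm$ integral. Let $u$ be the universal curve over $\overline{\mathcal M}_g$ and $\omega$ its dualizing sheaf. Let $\mathcal J$ be $\omega^a$ tensored with the bundle of $(m-1)$-jets of $\omega^a$ along the vector fields in $\omega^{-1}$. Its graded pieces are $\omega^{2a+k}$, $0\le k<m$. The natural map $\varphi\colon(u_*\omega^a)^{\otimes2}\to u_*\mathcal J$ is onto at $F$, because $H^1(mL_t)=0$.

We claim that the maximal minors of $\varphi$ vanish to order at least $\binom{m+1}3$ on each boundary divisor. Restrict to a general transversal disc. The total space is smooth and the central fiber has one node $xy=0$, with ideal $\mathfrak m$. Let $\mathcal I\subset\mathcal J$ be generated by the jets of local sections. Near the node these are $(h,Dh,\dots,D^{m-1}h)$, with $D=x\partial_x-y\partial_y$. The coefficient of $x^iy^j$ in $\mathcal I$ thus ranges over the span of the vectors $(1,n,\dots,n^{m-1})$, $-j\le n\le i$. Hence the graded pieces of $\mathcal I$ are $\mathfrak m^k\omega^{2a+k}$, and $\mathcal I$ has colength $\binom{m+1}3$. On the blow-up of the node,
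$$
(2a+k)\omega-kE=(\omega+E)+(2a-2)\omega+(k+1)(\omega-E),
$$
and $\omega-E$ is relatively nef. So $R^1u_*\mathcal I=0$ by Kawamata--Viehweg vanishing, and $u_*\mathcal I$ has the same colength in $u_*\mathcal J$. The claim follows.

Since $f_*\omega_f^a$ is nef \cite{Vi}, we get
$$
\binom{m+1}3\delta\le\sum_{k<m}\left(\binom{2a+k}2\kappa+\lambda\right).
$$
Now let $m\to\infty$.
\end{proof}

The next proof uses the generic graph of a correspondence (cf.\ \cite{Kr}). The idea that colliding vertices act as positive curvature is borrowed from \cite{O}.

\begin{lemma}\label{core}
Given $t<1$ there are $N_0$ and $\eta>0$ with the following property. If $g$ is large and $L_t$ is not nef, there is an $\eta$-connected cover $F\to\Gamma$ of degree $N$, with $2\le N\le N_0$.
\end{lemma}

\begin{proof}
All bounds below depend only on $t$.

\emph{Step 1.} Let $D$ be an irreducible curve with $L_t\cdot D<0$. It is neither $\Delta$ nor a fiber. Let $d_1,d_2$ be the degrees of its projections $p_1,p_2$, and $l=d_1+d_2$. We have $D\cdot\Delta>t(2g-2)l$. The index theorem and adjunction give
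$$
(D\cdot\Delta-l)^2\le2g(2d_1d_2-D^2)\le2g(l^2/2+2gl),
$$
so $l$ is bounded.

Replace $D$ by its normalization. Call $z\in D$ \emph{balanced} if $p_1(z)=p_2(z)$ and the two maps have the same local degree $a$ at $z$. If $\mu\ge a$ is their order of coincidence, give $z$ the multiplicity $\mu-a+1$. Let $b(D)$ be the sum of these multiplicities. We may arrange that $d_1=d_2=n$ is bounded and that $b(D)\ge\eta n(2g-2)$, for some $\eta>0$.

Indeed, let $r$ be the total ramification of $p_1$ and $p_2$. Then $b(D)\ge D\cdot\Delta-r$ and $|d_1-d_2|(2g-2)\le r$. So $D$ will do if $r<t(2g-2)$. Otherwise one projection, say $p_2$, has at least $cg$ ramification points, for some $c>0$. Each gives a non-diagonal branch $(u,\zeta u)$ of the fiber square of $p_2$, with $\zeta$ a root of unity. Some component contains a fixed proportion of these branches. Its image under $p_1\times p_1$ is not $\Delta$, its two projections have equal degree, and the branches give balanced points. We replace $D$ by it.

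\emph{Step 2.} Let $\Bbbk$ be the algebraic closure of the function field of $F$. The non-constant points of $F(\Bbbk)$ and $D(\Bbbk)$ are the vertices and edges of a directed graph, with $n$ edges entering and $n$ leaving each vertex. Let $\Omega$ be a connected component. Any finite part of $\Omega$ consists of maps from a single curve $Z$, and its vertices have a common degree $M$. Intersecting graphs of maps, put
$$
Q(x,y)=-\frac{(x\cdot y)}{M(2g-2)},\qquad Q'(e,e')=-\frac{(e\cdot e')}{M(2g-2)}
$$
for vertices and for edges. These matrices do not depend on $Z$. They are non-positive off the diagonal, and $Q(x,x)=1$. For a finitely supported function $\varphi$ the index theorem on $Z\times F$ gives
\begin{equation}\label{psd}
\langle Q\varphi,\varphi\rangle\ge-\Big(\sum\varphi(x)\Big)^2/(g-1).
\end{equation}
The projection formula gives $Q'p_i^*=p_i^*Q$. Put $\nabla=p_2^*-p_1^*$ and $L=\nabla^*\nabla$. Then $LQ=\nabla^*Q'\nabla=QL$.

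Let $h=\nabla\varphi$ and $\bar h(x)=(\sum_{p_1e=x}h(e)^2)^{1/2}$. We claim that
\begin{equation}\label{boch}
\langle Q\varphi,L\varphi\rangle=\langle Q'h,h\rangle\ge\langle Q'|h|,|h|\rangle+\eta\|h\|^2\ge\langle Q\bar h,\bar h\rangle+\eta\|\bar h\|^2.
\end{equation}
For the last inequality, split $Q'$ into blocks according to $p_1$. The $(x,y)$ block has row and column sums $Q(x,y)$. By the signs of its entries, it has norm at most $|Q(x,y)|$ if $x\ne y$, and is at least the identity if $x=y$.

For the first inequality, take a balanced point $z$ and a point of $Z$, and expand the edges through $z$ in Puiseux series there. Group in a \emph{cluster} those which have the same order $\epsilon$ and differ by terms of order at least $(\mu-a+1)\epsilon$. If $\mu=a$, every vertex of a cluster has $a$ entering and $a$ leaving edges in it. If $\mu>a$, it has one of each, because $p_1$ and $p_2$ map the disc defining the cluster bijectively onto the same disc. Hence $h$ has sum zero on each cluster. The local intersections within a cluster therefore contribute to $M(2g-2)(\langle Q'h,h\rangle-\langle Q'|h|,|h|\rangle)$ at least
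$$
(\mu-a+1)\epsilon\Big(\sum|h(e)|\Big)^2\ge(\mu-a+1)\epsilon\sum h(e)^2 .
$$
All other contributions are non-negative. For fixed $e$ and $z$, the orders $\epsilon$ at the points of $Z$ add up to $M/n$. This proves (\ref{boch}).

\emph{Step 3.} Suppose that $|\Omega|$ is infinite or tends to infinity along a sequence with $g\to\infty$. The entries of $Q$ are bounded, by (\ref{psd}). Choose roots. On a subsequence the graphs converge, ball by ball, to an infinite connected graph, and the entries of $Q$ converge. In the limit $Q\ge0$. As $1-Q$ has non-negative entries, $Q$ is a bounded operator on $\ell^2$. Let $q$ be the bottom of its spectrum. By (\ref{boch}), $QL\ge(q+\eta)L$. But $L$ commutes with $Q$ and is injective on $\ell^2$, so $Q\ge q+\eta$. This is absurd.

Thus $|\Omega|$ is bounded for large $g$. The equivalence relation generated by $D$ is then finite, and its quotient is a cover $F\to\Gamma$ with set of sheets $\Omega$. For adjacent sheets $w_{xy}\ge b(D)/(n(2g-2))\ge\eta$.
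\end{proof}

\section{Ordering the sheets}\label{ord}

In this section $G$ is any group acting transitively on a set $\Omega$ of $N\ge2$ elements. An \emph{orbital graph} is a $G$-orbit of unordered pairs. Its connected components are blocks. For a symmetric matrix $A$ indexed by a totally ordered set, let $s(A)$ be the vector
$$
s(A)_i=\sum_{j<i}A_{ij}-\sum_{j>i}A_{ij}.
$$
The mean of $s(A)_i^2$ over all orderings is
\begin{equation}\label{mean}
\frac13\Big(\sum_{j\ne i}A_{ij}\Big)^2+\frac23\sum_{j\ne i}A_{ij}^2 .
\end{equation}

\begin{definition}
A \emph{weight} is a symmetric, $G$-invariant, non-negative matrix $P$ on $\Omega$ with zero diagonal and row sums $1$. We let $\beta(P)$ be the minimum of $\|s(P)\|^2/N$ over all orderings. We call $P$ \emph{rational} if, whenever a component of an orbital graph is a cycle $\mathbb Z/n$ with $n$ odd, $P_{0u}$ is the same for all units $u$.
\end{definition}

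\begin{proposition}\label{order}
Suppose that every block with more than one element has at least $d$ elements, and let $P$ be a rational weight. Let $\rho$ be the maximum of $\sum_{j\in A}P_{ij}$ over the blocks $A\ni i$ of size exactly $d$, or $0$ if there are none. Then
$$
\beta(P)\le\beta_d-c_d(1-\rho),
$$
where $c_d\ge0$ depends only on $d$, and $c_d>0$ for $d\ne4$.
\end{proposition}

\begin{proof}
\emph{Step 1: easy cases.} By (\ref{mean}), $\beta(P)\le\frac13+\frac23\max P_{ij}$. An entry on an orbital graph of valency $v$ is at most $1/v$. On cycles of odd length $n$ it is at most $1/\phi(n)$, with $\phi$ the Euler function. So $\max P_{ij}$ is at most $\max(\rho,\frac12)$, $\max(\frac\rho2,\frac13)$, $\frac13$ for $d=2,3,4$ respectively. This settles these cases. From now on $d\ge5$.

Call an orbital graph \emph{special} if its components are cycles or complete graphs $K_5$. Suppose $P>1/10$ on one of them. By rationality its components have $n=5$ or $7$ elements, and $P$ is constant inside them, with row sum $\rho'>(n-1)/10$. Place these blocks one after another and order each at random. This gives
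$$
\beta(P)\le\rho'^2\beta_n+(1-\rho')^2\le\beta_n-(1-\rho')/10,
$$
which suffices. So we assume that $P\le1/10$ on special graphs.

\emph{Step 2: random walks.} Let $c$ be a weight with connected support. View it as a network of conductances, with effective resistances $R_{ij}$ (see \cite{LP} for the standard facts used below). Fix $i$. For $j,k\ne i$ put
$$
a=R_{ij},\quad b=R_{ik},\quad v=\frac{a+b-R_{jk}}2,\quad q_{jk}=\frac{(a-v)(b-v)}{ab-v^2},
$$
with $q_{jj}=0$. We have $0\le v\le\min(a,b)$.

Start the random walk of $c$ at a uniform point, and order $\Omega$ by first visits. For distinct $i,j,k$, let $\pi_x$ be the probability that $x$ is the first of the three. Write $R_{xy}=r_x+r_y$ on this triple. By transitivity, the mean hitting time from $x$ to $y$ is $NR_{xy}/2$, and the one from a uniform point does not depend on $y$. Hence
$$
\sum_x\pi_xR_{xy}=\sum_x\pi_xr_x+(1-2\pi_y)r_y
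$$
is the same for $y=i,j,k$. It follows that $\pi_i=(1-q_{jk})/2$. Likewise $i$ precedes $j$ with probability $1/2$. Since $s(P)_i=1-2\sum_{j>i}P_{ij}$, the mean of $\|s(P)\|^2/N$ is
\begin{equation}\label{walk}
1-2Q_c(P,P),\qquad\text{where } Q_c(P,P')=\sum_{j,k}P_{ij}P'_{ik}q_{jk}.
\end{equation}
In particular (\ref{walk}) is a convex function of the weight $P$.

Let $\mathcal C$ be the polytope of weights $c\le2P$. For $c\in\mathcal C$, possibly disconnected, let $m\ge d$ be the size of the components, and compute resistances and $Q_c$ within them. Put $u=1/m$, $r=1-u$ and $\tau=1/(m-1)$. Write $\mathbb E$ for the mean over independent $j,k$ with law $c_{i\,\cdot}$. The laws of Foster and Kirchhoff give
\begin{equation}\label{kir}
\mathbb E\,a=2r,\qquad\sum_kc_{ik}v=1\quad\text{for each }j.
\end{equation}

\emph{Step 3: for $c\in\mathcal C$, all resistances are at least $5/3$.} It suffices to find a function equal to $1$ at $i$ and $-1$ at $j$, with energy $\langle\varphi,(1-c)\varphi\rangle\le12/5$. Put $x=c_{ij}$. Extension by zero has energy $2+2x$, so we may assume $x>1/5$. The orbital graph of $ij$ is then not special, and has valency $3$ or $4$.

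In valency $4$ an edge lies in at most one triangle. Otherwise the components would be $K_5$ or octahedra, and an octahedron has blocks of size two. So each of $i,j$ has two further neighbors not adjacent to the other. Give them the values $t$ and $-t$ respectively. All entries of $c$ off this graph are at most $(1-4x)/2$. The energy is thus at most $2+2x-8t(3x-\frac12)+8t^2$, which is $43/18$ for $t=1/12$.

In valency $3$ the graph is arc-transitive. Its girth is at least $5$, since $K_4$, $K_{3,3}$ and the cube have blocks that are too small. The six vertices at distance two from $i$ have total conductance at most $1-3x$ to $i$, and a third of that total belongs to the two which are adjacent to $j$. The same test function has energy at most $2+2x-2t(6x-\frac23)+4t^2(2-3x)$, which is at most $107/45$ for $t=1/6$.

By (\ref{kir}) it follows that $m\ge6$, and that $a$ is constant on the support of $c$ if $m=6$.

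\emph{Step 4: for $c\in\mathcal C$ there is a weight $P'\ge c/2$, with the same support as $c$, such that}
$$
Q_c(P',P')\ge q_0:=\frac{1-\tau}3=\frac{1-\beta_m}2 .
$$
Let $a^*$ be the largest resistance on the support of $c$.

\emph{Case $a^*\le5$.} Take $P'_{ij}$ proportional to $c_{ij}R_{ij}^{5/3}$. Convexity and $\mathbb E\,a\le2$ give $\mathbb E(3a/5)^{5/3}\le0.9+0.1\cdot3^{5/3}<2$, so $P'\ge c/2$. Put $a/b=e^{2\ell}$ and $z=v/\sqrt{ab}$. By (\ref{kir}), $\mathbb E[a^{7/3}((1+\tau)b-2v)]=0$. After symmetrizing, this says that
$$
\Lambda=(1+\tau)\cosh\tfrac{4\ell}3-2z\cosh\tfrac{7\ell}3
$$
has mean zero for $P'\otimes P'$. Let $H=\frac94(q_{jk}-\frac13)+\tau-\Lambda$. For $j=k$ we have $H=1/4$. If $H\ge0$ for $j\ne k$, we obtain
$$
Q_c(P',P')\ge\tfrac13-\tfrac49\tau+\tfrac19\sum_j(P'_{ij})^2\ge q_0,
$$
because the sum has at most $m-1$ terms.

Put $\xi=\cosh\frac{4\ell}3-1$ and $y=\cosh\ell-1$. For $j\ne k$,
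$$
H=\frac{(1-2z)^2}{2(1+z)}+2z\big(\cosh\tfrac{7\ell}3-1\big)-(1+\tau)\xi-\frac{9zy}{2(1-z^2)}.
$$
We may assume $\ell\ne0$, so that $\tau\le1/6$. As $\cosh\frac{7\ell}3-1\ge\frac{49}{16}\xi$,
$$
H\ge\frac{(1-2z)^2}{2(1+z)}+\Big(\frac{49}8z-\frac76\Big)\xi-\frac{9zy}{2(1-z^2)}.
$$
Moreover $\frac{16}9y\le\xi\le\frac27$, since $\frac13\le a/b\le3$, and $y\le(1-z)^2/(2z)$, since $z\le e^{-|\ell|}$. If $z\le2/5$, replace $y$ by $\frac9{16}\xi$. The result is affine in $\xi$ and non-negative at $\xi=0$. Its value at $\xi=2/7$, times $1-z^2$, is
$$
\tfrac16-\tfrac{165}{112}z+\tfrac{13}3z^2-\tfrac{15}4z^3 .
$$
On $[0,\frac25]$ this has its minimum near $z=0.253$, where it exceeds $0.01$. If $z\ge2/5$, replace $\xi$ by $\frac{16}9y$. The result is affine in $y$ and non-negative at $y=0$. Its value at $y=(1-z)^2/(2z)$, times $108z$, is
$$
588z^3-1072z^2+623z-112 .
$$
On $[\frac25,1]$ this has its minimum near $z=0.735$, where it exceeds $0.25$. So $H\ge0$.

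\emph{Case $a^*>5$.} Let $P^0_{ij}=c_{ij}R_{ij}/(2r)$. Let $P^*$ be the weight carried by one orbital graph of resistance $a^*$ in the support of $c$. Write $q=q_{jk}$. We have $abq=(a-v)(b-v)+v^2q$, and $q\ge(5-3v)/(5+3v)$ by Step 3. So (\ref{kir}) and Jensen's inequality give
$$
4r^2Q_c(P^0,P^0)\ge4r^2-4r+\mathbb E\frac{10v^2}{5+3v}\ge4r^2-4r+\frac54,
$$
that is,
\begin{equation}\label{A}
Q_c(P^0,P^0)\ge q_0-\frac{1-16u^2}{48r^2}.
\end{equation}
If $a=a^*$, then $q\ge1-v/b-\psi(b/a^*)$, where
$$
\psi(\alpha)=\sup_{0\le x<1}\frac{\alpha x(1-x)^2}{1-\alpha x^2}.
$$
This function is increasing and convex, with $\psi(1/3)<0.0514$ and $\psi(1)=3-2\sqrt2<0.1716$. To bound $\mathbb E[b\,\psi(b/a^*)]$ from above we may therefore assume that $b$ takes only the values $5/3$ and $a^*$. The second value then contributes at most $\frac32(2r-\frac53)$ to $\mathbb E\,b$. Hence
$$
2rQ_c(P^*,P^0)\ge2r-1-0.0514\cdot2r-0.1202\cdot\tfrac32(2r-\tfrac53),
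$$
which gives
\begin{equation}\label{B}
Q_c(P^*,P^0)\ge q_0+\frac{\chi}{12r},\qquad\chi=1.022-1.22u .
\end{equation}
Take $P'=(P^0+xP^*)/(1+x)$ with $x=\chi/(12rq_0)<0.4$. Since $P^0\ge\frac56c$, we have $P'\ge c/2$. By (\ref{A}), (\ref{B}) and $Q_c(P^*,P^*)\ge0$,
$$
144r^2q_0(1+x)^2\big(Q_c(P',P')-q_0\big)\ge\chi^2-3q_0(1-16u^2).
$$
As $3q_0\le1-u$ and $u\le1/6$, the right side is at least $0.044-1.5u+14u^2$, which is positive.

\emph{Step 5: choice of the conductances.} Fix $\epsilon>0$. If $c$ and $P'$ are as in Step 4, then $P-P'$ lies in the tangent cone of $\mathcal C$ at $c$, and hence at all nearby points of $\mathcal C$. Effective conductances are continuous, so $1-2Q_{c'}(P',P')<\beta_m+\epsilon$ for all connected weights $c'$ near $c$. Cover $\mathcal C$ by finitely many small neighborhoods of this kind, with data $P'_l,m_l$, and take a subordinate partition of unity $\varphi_l$. The vector field $P-\sum\varphi_lP'_l$ points into $\mathcal C$. By Brouwer's theorem it vanishes at some $c$. Using a connected $c'$ close to $c$, and the convexity of (\ref{walk}), we get
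$$
\beta(P)\le\sum\varphi_l(c)\beta_{m_l}+\epsilon .
$$
Two distinct blocks of size $d$ share at most one point. As the neighborhoods are small, the $P'_l$ with $m_l=d$ and $\varphi_l(c)>0$ are therefore carried by a single system of such blocks. Their coefficients add up to at most $\rho$. Letting $\epsilon\to0$, we find $\beta(P)\le\rho\beta_d+(1-\rho)\beta_{d+1}$.
\end{proof}

\section{Reduction to admissible covers}\label{red}

Let $F\to\Gamma$ be a cover of degree $N\ge2$. After a base change its Galois closure extends to a family of admissible $G$-covers $Z\to Y$ over $B$, branched along disjoint sections \cite{HM,ACV}. Let $U$ be the stabilizer of a sheet and $\pi\colon X'=Z/U\to Y$. The sheets extend to maps $p_i\colon Z\to X'$. We write $E_i=p_i^*E$, and divide intersection numbers on $Z$ by $|U|$, so that $p_i^*$ is an isometry. Classes on $Y$ are pulled back without mention. For a class of degree zero on the fibers, $|E|^2=-E^2$ is non-negative by the index theorem.

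Let $K'$ and $K_Y$ be the relative canonical classes of $X'$ and $Y$. Then $K'=K_Y+R$, where $R=\sum(\ell_\xi-1)\xi$ is a sum of disjoint sections. For $i\ne j$ let
$$
D_{ij}=\sum\frac{|I_\zeta|}{\ell}\,\zeta .
$$
The sum is over the ramification sections $\zeta$ of $Z$ whose inertia group $I_\zeta$ has $i$ and $j$ in one orbit, and $\ell$ is the length of that orbit. Thus $\sum_jD_{ij}=R_i$, and $D_{ij}-w_{ij}K'_i$ has degree zero on the fibers. Order $\Omega$ and put $S_i=s(D)_i$. Since the sections are disjoint, for \emph{every} ordering
$$
\frac1N\sum_iS_i^2=\sum_\xi\frac{\ell_\xi^2-1}3\,\xi^2 .
$$
Adjunction gives $\kappa(X')=N\kappa(Y)-\sum(\ell_\xi^2-1)\xi^2$. A node of local degree $r$ over a node $y$ of thickness $e_y$ has thickness $e_y/r$. We obtain a form of Hirzebruch's signature formula \cite{H}:
\begin{equation}\label{sig}
\nu(X')=N\nu(Y)+\frac1N\sum_iS_i^2-\frac23\sum_ye_y\sum_{\text{over }y}\Big(r-\frac1r\Big).
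\end{equation}

We must now remove the rational tails of $Y$. A \emph{tail} is a side $T_y$, of arithmetic genus zero, of a separating node $y$ of a fiber. Contracting it raises $\kappa$ by $e_y$ and lowers $\nu$ by $e_y$, once the tails inside it have been contracted. Fix a set $\mathcal T$ of tails, any two of which are nested or disjoint. If $\gamma\ge1$ we always take all tails. We have $T_y^2=-1/e_y$, and $T_y\cdot T_{y'}=0$ for $y\neq y'$. Put
$$
K_0=K_Y-\sum_{\mathcal T}e_yT_y,\qquad\nu_0=\nu(Y)-\sum_{\mathcal T}e_y .
$$
For $\gamma\ge1$ these belong to the semistable model of $\Gamma$, and $K_0$ is nef.

Let $C$ run over the connected components of the curves $\pi^{-1}(T_y)$, $T_y\in\mathcal T$. Write $e=e_y$, and let $n$ be the degree of $C$ over $T_y$. Let $r_1,r_2,\dots$ be the local degrees of its nodes over $y$, and $h=\sum1/r_c$. Then $C^2=-n/e$ and $K_0\cdot C=0$, and distinct $C$ are orthogonal. If $p_a(C)=0$, call $C$ a \emph{leaf}, a \emph{bridge} or a \emph{fork} according as it has one, two or more nodes over $y$. Put
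$$
K=K'-\sum_{\text{leaves}}\frac enC .
$$
Leaves are tails of $X'$, so $K^2\le\kappa$, and $K$ is the nef class $\omega_f$ plus an effective vertical divisor. In particular $K\cdot\xi\ge0$. Also $K\cdot C\ge0$ for all $C$, with equality for leaves and bridges.

Let $W$ be a connected component of the preimage of $T_y$ in $Z$, with stabilizer $H$. The curves $C$ over $T_y$ correspond to the $H$-orbits $O\subset\Omega$, with $|O|=n$. Restricting to a nearby smooth fiber, we see that $H$ is generated by inertia generators $\sigma_\alpha$ at the branch points on $T_y$ and $\sigma_\infty$ at $y$, with product one. For $\sigma\in H$, let $\Pi_\sigma$ be the orthogonal projection of $\mathbb R^O$ onto the $\sigma$-invariants, averaged over the $H$-conjugates of $\sigma$. Let $m=\sum_\alpha\Pi_{\sigma_\alpha}$. Then
$$
D_{ij}\cdot W=\frac{|H|}{|U|}m_{ij},\qquad W^2=-\frac{|H|}{|U|e},\qquad\sum_{j\ne i}m_{ij}=1+\frac{K'\cdot C}n .
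$$
For each $C$ choose a symmetric, non-negative, $H$-invariant matrix $\mu$ on $O$, and transport it to the conjugates of $W$. Put
$$
\widetilde D_{ij}=D_{ij}+\sum_We\,\mu_{ij}W,\qquad\widetilde R_i=\sum_{j\ne i}\widetilde D_{ij},\qquad\widetilde S_i=s(\widetilde D)_i .
$$
From (\ref{sig}) and orthogonality we get, for every ordering,
\begin{equation}\label{fund}
\nu\le N\nu_0+\frac1N\sum_i\widetilde S_i^2-\sum_Ce\,\Theta_C .
\end{equation}
Here, with the induced ordering on $O$,
$$
\Theta_C=2\langle s(m),s(\mu)\rangle-\|s(\mu)\|^2-\frac n3-\frac{2h}3,
$$
increased by $1/n$ if $C$ is a leaf. We write $J$ for the matrix with all entries $1$.

\begin{lemma}\label{local}
If $\mu=J/n$, then $\Theta_C\ge-1/n$ for a fork, and $\Theta_C\ge0$ if $C$ is a leaf or $p_a(C)>0$. If $C$ is a bridge and $\mu=m$, then $\Theta_C\ge0$.
\end{lemma}

\begin{proof}
The matrix
$$
E=\sum_\alpha(1-\Pi_{\sigma_\alpha})+(1-\Pi_{\sigma_\infty})-2(1-J/n)
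$$
acts by a scalar on each irreducible summand of $\mathbb C^O$. These scalars are non-negative by Scott's inequality \cite{Sc}: for generators with product one of a non-trivial irreducible group on $V$, the codimensions of the fixed spaces add up to at least $2\dim V$. By the Hurwitz formula, $E$ has trace $2p_a(C)$.

Off the diagonal $m=J/n-E-E'$, where $E'=\Pi_{\sigma_\infty}-J/n$. Both $E$ and $E'$ have zero row sums. Let $u_E(l)$ and $u_{E'}(l)$ be the values of these quadratic forms on the indicator of the first $l$ elements of $O$, and let $u$ be their sum. Then $s(m)_l=(2l-n-1)/n+u(l-1)-u(l)$. Omit the extra term for leaves. Summation by parts gives
$$
\Theta_C=\frac4n\sum_lu(l)-\frac1{3n}-\frac{2h}3
$$
for $\mu=J/n$. For $\mu=m$ one has to add $\sum(u(l)-u(l-1))^2$.

Since $u_E(l-1)+u_E(l)\ge E_{ll}/2$, we have $\frac4n\sum u_E\ge2p_a(C)/n$. Next, $u_{E'}(l)=\sum_cV_c/r_c$, where $V_c$ is the variance of the number of the first $l$ elements lying in a random $H$-translate of the $c$-th cycle of $\sigma_\infty$. That number is an integer with mean $lr_c/n$. So $V_c\ge b(lr_c/n)$, where $b(x)=\{x\}(1-\{x\})$. If $n_c\ge n/r_c$ is the denominator of $r_c/n$, the mean of $b(lr_c/n)$ over $l$ is $(1-n_c^{-2})/6$. Hence
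$$
\frac4n\sum u_{E'}\ge\frac{2h}3-\frac2{3n},
$$
and the first assertion follows.

For a bridge put $x=r_1/n$, so that $h=1/(nx(1-x))$. Then $u\ge u_0$, where $u_0(l)=h\,b(lx)$. The first differences of $u_0$ are at most $1/n$ in absolute value. The convex function $u\mapsto\Theta_C$ thus has non-negative partial derivatives at $u_0$, and it suffices to evaluate it there. For $t\in[0,1)$, the difference $b(t+x)-b(t)$ is $x(1-x-2t)$ if $t<1-x$, and $(1-x)(2t+x-2)$ otherwise. Summing the squares we find
$$
\sum(u_0(l)-u_0(l-1))^2=\frac1{3n}+\frac{2h}{3n_1^2},\qquad\frac4n\sum u_0=\frac{2h}3\Big(1-\frac1{n_1^2}\Big).
$$
So the value at $u_0$ is zero.
\end{proof}

In the next statement $\mu=m$ on bridges and $\mu=J/n$ otherwise. The correction that we make to $K$ is modelled on Zhang's admissible dualizing sheaf \cite{Z}.

\begin{proposition}\label{asym}
Fix $N$ and $\eta$. Suppose that $F\to\Gamma$ is $\eta$-connected, and let $g\to\infty$. For a suitable $\mathcal T$ there are a real class $T$ on $X'$, a rational weight $P$ and $x\in[0,1]$ such that
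$$
0<T^2\le\kappa+o(\kappa),\quad 0<T\cdot\widetilde R\le(1-x)T^2,\quad T_i\cdot\widetilde D_{ij}=P_{ij}\,T\cdot\widetilde R,
$$
and such that, for every ordering,
\begin{equation}\label{f1}
\nu\le N\nu_0+\frac1N\sum_i\widetilde S_i^2+\frac{\kappa-T^2}3+o(\kappa).
\end{equation}
Consequently
\begin{equation}\label{f2}
\nu\le N\nu_0+\beta(P)(1-x)^2T^2+\frac{\kappa-T^2}3+o(\kappa).
\end{equation}
If $\theta\le1/36$, then $N\nu_0\le xT^2/6+o(\kappa)$. If $\gamma\ge2$ and the semistable model of $\Gamma$ satisfies $\nu\le\beta\kappa$, with $\beta\geq0$, then $N\nu_0\le\beta xT^2$.
\end{proposition}

\begin{proof}
Put $\Phi=\sum_{\text{forks}}\frac enC$ and $\Xi=\sum_{\text{forks}}\frac en$. Then $\Phi^2=-\Xi$ and $K\cdot\Phi\ge\Xi$. By Lemma \ref{local}, the last term of (\ref{fund}) is at most $\Xi$. Moreover
$$
\widetilde R=K-K_0-\Phi-\Phi',
$$
where $\Phi'$ is an effective combination of the curves $C$ of positive genus.

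\emph{Step 1.} If $\gamma=0$, let $\mathcal T$ consist of the tails with at most $\sqrt g$ branch points. We claim that
\begin{equation}\label{rat}
\nu_0=O(\kappa/\sqrt g),\qquad K\cdot K_0\ge-O(\kappa/\sqrt g),\qquad K^2\ge-O(\kappa/g).
\end{equation}
Let $L=\pi_*K$, a class on $Y$ of degree $2g-2$ on the fibers. For each node $y$, let $k_y$ be the smaller of the degrees of $L$ on its two sides. Then $0\le k_y\le N\sqrt g$ for the nodes of $\mathcal T$, and $k_y\ge\sqrt g-N$ for the others. Comparing $Y$ with a $\mathbb P^1$-bundle, one finds
\begin{equation}\label{ruled}
K\cdot K_Y+\frac{L^2}{2g-2}=\sum_ye_yk_y\Big(1-\frac{k_y}{2g-2}\Big).
\end{equation}
Also $K\cdot K_Y\le K^2\le\kappa$. Put $\Lambda=\kappa+|L^2|/g$. Then $\sum e_yk_y=O(\Lambda)$. Hence $\nu_0$, the total thickness of the nodes outside $\mathcal T$, is $O(\Lambda/\sqrt g)$, and
$$
K\cdot K_0=K\cdot K_Y-\sum_{\mathcal T}e_yk_y\ge-\frac{L^2}{2g-2}-O(\Lambda/\sqrt g).
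$$
So it suffices to prove that $L^2=O(\kappa)$.

The numbers $\Xi$, $K^2$ and $K\cdot\widetilde R$ are $O(\Lambda)$, and so are the non-negative numbers $K_i\cdot\widetilde D_{ij}$. Average (\ref{fund}) over all orderings and use $\nu\ge-\kappa/3$. By (\ref{mean}) we get $\widetilde R^2+2\sum_j\widetilde D_{ij}^2\ge-O(\Lambda)$, that is,
$$
|\widetilde R-(1-\theta)K|^2+2\sum_j|\widetilde D_{ij}-w_{ij}K_i|^2=O(\Lambda).
$$
Since $\widetilde D_{ij}=\widetilde D_{ji}$, we get $|K_i-K_j|^2=O(\Lambda)$ whenever $w_{ij}\ge\eta$. By connectedness this holds for all $i,j$. Thus $L^2=\sum_jK_i\cdot K_j=O(\Lambda)$, and so $L^2=O(\kappa)$.

For $\gamma\ge1$ we simply have $K^2\ge K\cdot K_0\ge0$.

\emph{Step 2.} Let $\epsilon=g^{-1/4}$ and
$$
T=K-(1-\epsilon)\Phi+\frac{\epsilon\kappa}{2g-2}F .
$$
Clearly $T\cdot C\ge0$ for all $C$. Let $\xi$ be a ramification section, and let $\Psi$ be the sum of $\frac enC$ over the leaves and forks that meet it. Then $(\xi+\Psi)^2=\Phi\cdot\xi-K\cdot\xi$ and $K\cdot\Psi\le N\,\Phi\cdot\xi$. The inequality $(K-(2g-2)(\xi+\Psi))^2\le0$ gives
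$$
2g\,K\cdot\xi\ge(2g-2-2N)\,\Phi\cdot\xi+\frac{K^2}{2g-2}.
$$
So $T\cdot\xi>0$ for large $g$. Therefore $T_i\cdot\widetilde D_{ij}\ge0$ and $T\cdot\widetilde R>0$. Each $\zeta$ or $W$ occurring in $\widetilde D_{ij}$ is preserved by an element of $G$ taking $i$ to $j$. Hence $T_i\cdot\widetilde D_{ij}$ is symmetric in $i,j$, and defines a weight $P$.

By the formula for $\widetilde R$,
$$
T\cdot\widetilde R\le T^2-T\cdot K_0-\epsilon\kappa .
$$
In view of (\ref{rat}), $T^2>0$ and we may take $x=\max(0,T\cdot K_0)/T^2$. Furthermore $T^2\le(1+2\epsilon)\kappa-3(1-\epsilon)^2\Xi$, so $\Xi\le(\kappa-T^2)/3+o(\kappa)$. This proves (\ref{f1}). The index theorem gives $\widetilde S_i^2\le(T_i\cdot\widetilde S_i)^2/T^2$, whence (\ref{f2}).

\emph{Step 3: $P$ is rational.} Expand $T_i\cdot\widetilde D_{ij}$ over the sections $\zeta$ and the curves $W$. Bridges contribute nothing, as $T\cdot C=0$ for them. Every other term is attached to a pair of subgroups $M_0\subset M_1$, each a stabilizer of some $\zeta$ or $W$. It vanishes unless $i,j$ lie in one $M_0$-orbit. Otherwise it depends only on the isomorphism classes of the $M_0$-orbit and of the $M_1$-orbit of $i$.

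Let $A=\mathbb Z/n$ be an odd cycle as in the definition, and $u$ a unit. The stabilizers of $A$ in $M_0$ and $M_1$ act on $A$ through two nested subgroups of the dihedral group. Choose $\alpha(i)=ui+c$ fixing the center of a reflection in the smallest of the two that contains one, if any does. Then $\alpha$ normalizes both subgroups and takes their orbits to isomorphic orbits. So the term is unchanged when $(i,j)\in A^2$ is replaced by $(\alpha i,\alpha j)$. Summing, we get $\sum_iP_{i,i+1}=\sum_iP_{i,i+u}$. The stabilizer of $A$ in $G$ induces all translations, so $P_{01}=P_{0u}$.

\emph{Step 4.} For $\gamma=0$ the bound on $\nu_0$ is in (\ref{rat}). For $\gamma=1$ we have $K_0\equiv\frac18\nu_0F$, so $N\nu_0=4NxT^2/(g-1)$. For $\gamma\ge2$ the index theorem gives both $K_0^2\le2\theta\,T\cdot K_0$ and $K_0^2\le x^2T^2$. We conclude by $N\nu_0\le3K_0^2$ and by $N\nu_0\le\beta K_0^2$ respectively.
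\end{proof}

In prime degree the average over all orderings gives an exact inequality.

\begin{lemma}\label{prime}
If $N$ is prime, $\theta\le1/10$ and $g$ is large in terms of $N$, then $\nu\le\beta_N(1-\theta)\kappa$. Equivalently, $\mathrm s(f)\ge\mathrm s_{N,\gamma}(g)$.
\end{lemma}

\begin{proof}
By Burnside's theorem, $G$ is doubly transitive or a group of affine maps of $\mathbb F_N$ containing the translations. In both cases $w_{ij}$ is constant. (In the second, average each inertia group over its conjugates by translations.)

Take $\mu=J/n$ on leaves and $\mu=J/(n-1)$ otherwise, so that $\widetilde R=K-K_0$. If $C$ is not a leaf and $k=K\cdot C$, the mean of $\Theta_C$ over all orderings is
$$
\overline\Theta_C=\frac23\Big(k+1-h+\frac{2k+1}{n-1}\Big)\ge\max\Big(\frac{2k}{3N},\,2\beta_Nk-n\Big).
$$
The second bound follows from $h\le n$. For the first, $h\le k$ in positive genus, while in genus zero $h\le k+1+\frac1{n-k-1}\le k+1+\frac{k+1}{n-1}$.

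The class $u_{ij}=\widetilde D_{ij}-\widetilde R_i/(N-1)$ has degree zero on the fibers. Averaging (\ref{fund}) gives
\begin{equation}\label{av}
\nu\le N\nu_0+\beta_N(K-K_0)^2-\frac23\sum_j|u_{ij}|^2-\sum_Ce\,\overline\Theta_C .
\end{equation}
If $\gamma\ge2$, the inequality $(K_0-\theta K)^2\le0$ yields
$$
(K-K_0)^2\le(1-\theta)K^2-(1/\theta-1)K_0^2,
$$
and we conclude by $N\nu_0\le3K_0^2$. If $\gamma=1$, then $(K-K_0)^2=K^2-(g-1)\nu_0/2$, which suffices.

If $\gamma=0$, choose in each fiber a component such that every tail not containing it carries at most half of the ramification. Let $\mathcal T$ consist of these tails. Then $\nu_0=K_0^2=0$, and $k_y=K\cdot\pi^*T_y\le g-1+N$. By (\ref{ruled}),
$$
(K-K_0)^2=K^2+\frac{L^2+\sum e_yk_y^2}{g-1},\qquad L^2=NK^2+\frac12\sum_j|K_i-K_j|^2 .
$$
Now $K_i-K_j=(N-1)(u_{ji}-u_{ij})$, and for large $g$
$$
\frac{\beta_Nk_y^2}{g-1}\le\max\Big(\frac{2k_y}{3N},\,2\beta_Nk_y-N\Big).
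$$
So the last two terms of (\ref{av}) absorb the contributions of $|K_i-K_j|^2$ and of $k_y^2$. We are left with $\nu\le\beta_N(1+\frac N{g-1})K^2$.
\end{proof}

\section{The bounds}\label{bound}

\begin{theorem}\label{main}
For every $d\ge2$ and $\epsilon>0$ there is $g_0$ with the following property. Let $f\colon X\to B$ be a semistable fibration of genus $g\ge g_0$, not locally trivial. If its general fiber has no morphism of degree $n$ onto a curve with $2\le n<d$, then
$$
\mathrm s(f)\ge\frac{12(d-1)}{2d-1}-\epsilon .
$$
\end{theorem}

\begin{proof}
We must show that $\nu\le(\beta_d+o(1))\kappa$. Fix a rational $t\in(0,1)$ with $\frac13+8t+32t^2\le\beta_d$. If $L_t$ is nef then $L_{2t}$ is ample. By Lemma \ref{jets}, every semistable fibration with $L_t$ nef thus satisfies $\nu\le\beta_d\kappa$.

Starting from $F_0=F$, apply Lemma \ref{core} repeatedly to get covers $F_0\to F_1\to\cdots$. Let $\theta_l$ be the number $\theta$ of $F\to F_l$. Stop when $\theta_l\le1/36$ or $L_t$ is nef on $F_l\times F_l$. We have $\theta_{l+1}\le(1-\eta)\theta_l$, so the number of steps and the total degree are bounded in terms of $d$. As long as $\theta_l>1/36$ the genus of $F_l$ is therefore large, and the lemma does apply.

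If we stop at $F_0$ we are done. Otherwise let $\Gamma$ be the last curve and $N$ the degree of $F\to\Gamma$. Let $\bar\imath\ne\bar\jmath$ be sheets of $F_l\to\Gamma$, and let $i$ be a sheet of $F\to\Gamma$ over $\bar\imath$. The projection formula gives $\sum w_{ij}=\theta_lw_{\bar\imath\bar\jmath}$, where $j$ runs over the sheets above $\bar\jmath$. By induction on $l$, the cover $F\to\Gamma$ is $\eta/(36N)$-connected.

By hypothesis its blocks have one element or at least $d$. Proposition \ref{order} gives $\beta(P)\le\beta_d$ in (\ref{f2}). Under either stopping condition, $N\nu_0\le\beta_dxT^2+o(\kappa)$. Since $x+(1-x)^2\le1$,
$$
\nu\le\beta_dT^2+\frac{\kappa-T^2}3+o(\kappa)\le\beta_d\kappa+o(\kappa).
$$
\end{proof}

\begin{theorem}\label{gon}
Let $k\ge2$, let $p$ be its least prime factor, and put $\gamma_k=\max(0,2k/p-3)$. There is $g_0(k)$ such that every semistable fibration of genus $g\ge g_0(k)$, not locally trivial, whose general fiber has gonality $k$ satisfies
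$$
\mathrm s(f)\ge\frac{24(p-1)(g-1)}{2(2p-1)(g-1)-p(p+1)(\gamma_k-1)} .
$$
\end{theorem}

\begin{proof}
Suppose there are counterexamples with $g\to\infty$. They satisfy $\nu\ge(\beta_p-o(1))\kappa$. Take a pencil $F\to\mathbb P^1$ of degree $k$, and let $\eta=1/(36k)$. The components of the graph $w_{ij}\ge\eta$ on its sheets are blocks. They define an $\eta$-connected intermediate cover $F\to\Gamma$ with $\theta\le1/36$. The sizes of its blocks divide $k$, so Proposition \ref{order} applies with $d=p$. By (\ref{f2}),
$$
\nu\le\Big(\frac x6+\big(\beta_p-c_p(1-\rho)\big)(1-x)^2\Big)T^2+\frac{\kappa-T^2}3+o(\kappa).
$$
As $\beta_p>1/3$ and $c_p>0$, it follows that $T^2/\kappa\to1$, $x\to0$ and $\rho\to1$.

In particular there is a system of blocks of size $p$ attaining $\rho$. Let $F\to\Gamma'$ be the corresponding cover, with invariants $\gamma'$ and $\theta'$. We claim that $\theta'\to0$. Let $E_i=\sum\widetilde D_{ij}$, the sum being over the block of $i$. Place the blocks one after another, order each at random, and average (\ref{f1}). The part of $\widetilde S_i$ coming from other blocks has square at most $(1-\rho)^2T^2$. The remaining part has mean zero. Its mean square is at most $\beta_pE_i^2$, by (\ref{mean}) and because $w_{ij}$ is constant in a block of prime size. Finally $(E_i-(1-\theta')T_i)^2\le0$ and $T_i\cdot E_i\le T^2$, so $E_i^2\le(1-\theta'^2)T^2$. Hence $\nu\le\beta_p(1-\theta'^2)\kappa+o(\kappa)$, which proves the claim.

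Lemma \ref{prime} now gives $\mathrm s(f)\ge\mathrm s_{p,\gamma'}(g)$. The curve $\Gamma'$ has gonality $k/p$, and its gonality is at most $(\gamma'+3)/2$. So $\gamma'\ge\gamma_k$ and $\mathrm s(f)\ge\mathrm s_{p,\gamma_k}(g)$, a contradiction.
\end{proof}

\begin{remark}
The theorem also gives the sharp bound for Clifford index $c$, on taking $k=c+2$. Indeed, a curve of Clifford index $c$ and sufficiently large genus has gonality $c+2$ \cite{CM}.
\end{remark}

\section{Examples}\label{ex}

The first example attains the bound of Theorem \ref{gon}. It deforms the cyclic covers of \cite{CS} and \cite{E} so as to make them semistable. The second shows that the constant of Theorem \ref{main} cannot be raised.

\begin{example}\label{one}
Let $\Gamma$ have genus $\gamma$, and let $\mathcal L$ be a line bundle of large bidegree $(a,b)$ on $\Gamma\times\mathbb P^1$. In its total space consider the surface
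$$
X:\quad z^n+u_1z^{n-1}+\dots+u_n=0,\qquad u_i\in H^0(\mathcal L^i)\text{ general},
$$
fibered over $B=\mathbb P^1$. A singular point of $X$ imposes four conditions on the $u_i$, and so does a singular point of a fiber that is not a node. Hence $X$ is smooth and its fibers are nodal. The sheaf $\omega_f$ is the pullback of $\omega_\Gamma\otimes\mathcal L^{n-1}$, so $f$ is semistable. The direct image of $\mathcal O_X$ is $\bigoplus_{i<n}\mathcal L^{-i}$. We find
\begin{gather*}
2g-2=n(2\gamma-2)+n(n-1)a,\qquad\kappa=4(n-1)b(g-1),\\
\lambda=\frac{n(n-1)b}6\big((2n-1)a+3(\gamma-1)\big),
\end{gather*}
so that $\mathrm s(f)=\mathrm s_{n,\gamma}(g)$.

Take $n=p$ and $\Gamma$ general of genus $\gamma_k$, hence of gonality $k/p$. For large $a$, every pencil of degree at most $k$ on $F$ factors through $\Gamma$, by the Castelnuovo--Severi inequality. So $F$ has gonality $k$, and equality holds in Theorem \ref{gon} for all large $g$ in an arithmetic progression.
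\end{example}

\begin{example}
Take $n=d$, $\Gamma=\mathbb P^1$ and $a=b$. In the projective completion of $\mathcal L$ consider the surface $\sum_{i=0}^du_iz^{d-i}=0$, with $u_i\in H^0(\mathcal L^i(1,1))$ very general. It is again semistable over $B$. As polynomials in $a$, its invariants $\kappa$ and $\lambda$ have the same leading terms as in Example \ref{one}. So the slope tends to $12(d-1)/(2d-1)$ as $a\to\infty$.

The very general fiber is a very general hyperplane section of a rational surface, and thus has simple Jacobian \cite{CG}. It therefore has no morphism of degree greater than one onto a curve of positive genus. Its pencil of degree $d$ has monodromy $S_d$, so for large $a$ the Castelnuovo--Severi inequality excludes pencils of smaller degree. The hypothesis of Theorem \ref{main} is thus satisfied.
\end{example}

\end{document}
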